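\documentclass[11pt,reqno]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Second Derivative Estimates for Generalized Forchheimer Flows in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study generalized Forchheimer flows of slightly compressible fluids in a three-dimensional porous medium. The Forchheimer polynomial has degree at most two, which covers the two-term, three-term and power laws, and its Darcy term is allowed to vanish. For time-dependent Dirichlet data, the Hessian of the pressure is shown to be H\"older continuous in the interior and bounded up to the boundary. The bounds are independent of the coefficients of the normalized polynomial and, for large time, of the initial data. In particular, $q$-harmonic functions in $\R^3$ are of class $C^{2,\sigma}$ for every $q\in[4/3,2)$. The proof rests on a weighted inequality for divergence-free vector fields.
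\end{abstract}

\section{Introduction}

When a fluid moves quickly through a porous medium, its velocity $v$ is no longer proportional to the gradient of the pressure $p$. Forchheimer's laws \cite{Forch,Bear} and their generalization in \cite{ABHI} describe this by a relation $g(|v|)v=-\nabla p$, where $g$ is a sum of powers. For slightly compressible fluids they lead to a quasilinear parabolic equation for the pressure. Interior estimates for this equation are found in \cite{HKP}. Hoang and Kieu \cite{HK} bounded $\nabla p$ and $p_t$ up to the boundary, with large-time bounds that do not involve the initial data.

The next question is whether the pressure has bounded second derivatives. If the Darcy coefficient $g(0)$ is positive, a gradient bound makes the equation uniformly parabolic, and Schauder's theory applies. The resulting constants, however, blow up as inertia comes to dominate viscosity, which is the regime Forchheimer's laws are meant for. The reason is that, after scaling, $g$ tends to a pure power $s^\alpha$, and the spatial operator tends to
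\[
\Delta_q p=\nabla\cdot(|\nabla p|^{q-2}\nabla p),\qquad q=1+\frac1{1+\alpha}\in(1,2).
\]
This is the $p$-Laplacian, with the letter $q$ used because $p$ is the pressure. The two-term law gives $q=3/2$ and the three-term law gives $q=4/3$. Thus a Hessian estimate valid for all flow rates must contain a Hessian estimate for $q$-harmonic functions near their critical points.

The latter belongs to a long-standing problem. It is classical that $q$-harmonic functions have H\"older continuous gradients \cite{Ural,DiB,Lewis}, and much is known about second derivatives in Lebesgue spaces, see, e.g., \cite{MW,CM}. In the plane, Iwaniec and Manfredi \cite{IM} found the optimal regularity by complex methods, and it exceeds $C^2$ when $q<2$. In higher dimensions the optimal regularity is open. The case of $q$ close to $2$ is studied in \cite{PRS} and in the recent preprints \cite{LL,Near2}, which are the closest works to this one; homogeneous examples in that regime are constructed in \cite{KS}. For $q>2$, the related $C^{q'}$-conjecture has been proved in the plane \cite{ATU}, for $q$ near $2$ \cite{LL}, for large $q$ \cite{MWZ}, and under axial symmetry \cite{Oh}. We know of no result that bounds the Hessian in $\R^3$ for $q=3/2$ or $q=4/3$.

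In this paper we prove that \emph{every $q$-harmonic function in three dimensions is of class $C^{2,\sigma}$ when $4/3\le q<2$}. More generally, for all Forchheimer polynomials of degree at most two, we obtain interior $C^{2,\sigma}$-estimates and global $C^{1,1}$-estimates for the time-dependent problem, uniformly in the coefficients. For steady flows the interior estimate reads
\begin{equation}\label{steady}
R\,\|\nabla^2p\|_{L^\infty(B_{R/2})}+R^{1+\sigma}[\nabla^2p]_{C^\sigma(B_{R/2})}\le C\|\nabla p\|_{L^\infty(B_R)},
\end{equation}
just as for Darcy's law, with $C$ and $\sigma$ depending only on the exponents in $g$. We do not settle the range $1<q<4/3$, nor dimensions four and higher.

The main idea is to estimate the velocity rather than the pressure. For a pure power one has $|v|=|\nabla p|^{q-1}$, so it suffices to show that $v$ is H\"older continuous with an exponent strictly larger than $q-1$. To this end we construct a quadratic form in $\nabla v$ that is pointwise non-positive for the flows in question, while its weighted integral is coercive on all divergence-free fields. Power weights and spherical harmonics go back to Cordes \cite{Cordes}, see also \cite{Kosh}. Related $L^2$-arguments in the plane are due to Baernstein and Kovalev \cite{BK}, and a gain from the divergence-free condition appears in the Hardy inequality of Costin and Maz'ya \cite{CoM}. The new ingredient is the form itself, which treats radial and tangential derivatives differently. To pass from the velocity to the Hessian we use an alternative between small and large gradients, as in Ara\'ujo, Teixeira and Urbano \cite{ATU}, and adapt it to laws that change type from one scale to another.

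Section \ref{prelim} introduces the equation and its scaling, and section \ref{previous} lists the known estimates that we use. In section \ref{weighted} we define the quadratic form and prove its two properties. They give the H\"older estimate for the velocity, Theorem \ref{velthm}, in section \ref{velocity}. Section \ref{stagnation} transfers this estimate to general polynomials, to time-dependent flows, and to the boundary. The main interior results are Theorems \ref{intthm} and \ref{qthm} in section \ref{interior}. The global and large-time results are Theorems \ref{globthm} and \ref{datathm} in section \ref{global}.

\section{Preliminaries}\label{prelim}

The space dimension is three. We fix $N\ge1$ and real exponents
\begin{equation}\label{exps}
0=\alpha_0<\alpha_1<\dots<\alpha_N\le2,
\end{equation}
and consider the generalized Forchheimer equation
\begin{equation}\label{law}
g(|v|)v=-\nabla p,\qquad g(s)=a_0+a_1s^{\alpha_1}+\dots+a_Ns^{\alpha_N}.
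\end{equation}
The coefficients $a_i$ are non-negative and not all zero. We say that $g$ is \emph{normalized} if $g(1)=1$.

For $\xi>0$, let $s(\xi)$ be the positive root of $sg(s)=\xi$, and let $K(\xi)=s(\xi)/\xi$. Then \eqref{law} is equivalent to $v=-K(|\nabla p|)\nabla p$, with $v=0$ where $\nabla p=0$. The pressure equation of \cite{ABHI,HK}, with a source term added, is
\begin{equation}\label{eq}
p_t=\nabla\cdot(K(|\nabla p|)\nabla p)+f.
\end{equation}

Logarithmic differentiation of $sg(s)=\xi$ gives
\begin{equation}\label{theta}
\theta(\xi):=-\frac{\xi K'(\xi)}{K(\xi)}=\frac{sg'(s)}{g(s)+sg'(s)}\in\Big[0,\frac23\Big],\qquad
\frac{\xi s'(\xi)}{s(\xi)}=1-\theta(\xi)\in\Big[\frac13,1\Big].
\end{equation}
In particular, for normalized $g$,
\begin{equation}\label{smin}
s(\xi)\ge\min\{\xi,1\}.
\end{equation}
The derivative of the map $y\mapsto K(|y|)y$ is the matrix
\begin{equation}\label{Amat}
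\A(y)=K(|y|)\Big(I-\theta(|y|)\frac{y\otimes y}{|y|^2}\Big).
\end{equation}
If $g(s)=s^{\alpha_i}$ with $i\ge1$, then the operator in \eqref{eq} is $\Delta_{q_i}$, where
\[
q_i=1+\frac1{1+\alpha_i}\in\Big[\frac43,2\Big).
\]

\textbf{Scaling.} For $\mu>0$, let $g_\mu$ be the normalized polynomial with exponents \eqref{exps} and coefficients
\begin{equation}\label{amu}
a_i(\mu)=\frac{a_i\,s(\mu)^{\alpha_i}}{g(s(\mu))}.
\end{equation}
The functions associated with it are $s_\mu(\xi)=s(\mu\xi)/s(\mu)$ and $K_\mu(\xi)=K(\mu\xi)/K(\mu)$. If $p$ solves \eqref{eq} and $r>0$, then
\begin{equation}\label{scale}
u(y,\tau)=\frac{p\big(x_0+ry,\ t_0+r^2\tau/K(\mu)\big)-p(x_0,t_0)}{r\mu}
\end{equation}
solves \eqref{eq} with the polynomial $g_\mu$ and the source $rf/s(\mu)$. Moreover,
\begin{equation}\label{scale2}
\nabla u=\frac1\mu\nabla p,\qquad \nabla^2u=\frac r\mu\nabla^2p,\qquad u_\tau=\frac r{s(\mu)}\,p_t.
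\end{equation}
Hence there is no loss of generality in assuming that $g$ is normalized.

\section{Previous results}\label{previous}

Let $U\subset\R^3$ be a bounded domain with boundary $\Gamma$, and fix $\gamma\in(0,1)$. Whenever boundary values are involved, $\Gamma$ is of class $C^{2,\gamma}$.

\textbf{Constants.} The letters $C$ and $c$ stand for positive numbers that may change between occurrences. They may depend on the exponents \eqref{exps}, on $\gamma$, and on the quantities named in each statement. They never depend on the coefficients $a_i$.

\textbf{Model domains.} A model domain $D$ is either the unit ball $B_1$ (interior case) or a set $\{y\in B_1:y_3>h(y')\}$ (boundary case). Here $y'=(y_1,y_2)$, and $h$ is a $C^2$-function on the unit disc with $h(0)=0$, $\nabla h(0)=0$ and $|\nabla^2h|\le1/2$. In the boundary case, we say that $u$ has boundary value $\varphi$ if $\varphi$ is a function on the unit disc and $u(y',h(y'))=\varphi(y')$ on the part of the graph inside $B_1$.

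\begin{theorem}[cf.\ \cite{Lieb91}; \cite{Ant}, Theorems 1.1, 1.2 and Corollary 1.4]\label{C1}
Let $g$ be normalized and $L>0$.

{\rm (i)} There is $\sigma_0\in(0,1)$, independent of $g$ and $L$, with the following property. Let $u$ be Lipschitz in a model domain $D$, with $|u|\le L$ and $|\nabla\cdot(K(|\nabla u|)\nabla u)|\le L$. In the boundary case, let $u$ have boundary value $\varphi$ with $\|\varphi\|_{C^2}\le L$. Then
$\|u\|_{C^{1,\sigma_0}(\bar D\cap B_{3/4})}\le C(L)$.

{\rm (ii)} Let $u$ have finite energy in $U$, with $|\nabla\cdot(K(|\nabla u|)\nabla u)|\le L$ in $U$ and $u=\Psi$ on $\Gamma$, where $\|\Psi\|_{C^2(\bar U)}\le L$. Then $u$, $\nabla u$ and a H\"older seminorm of $\nabla u$ are bounded on $\bar U$ by $C(L,U)$.
\end{theorem}

The local estimates in \cite{Ant} also involve the energy of $u$. This is bounded in terms of $L$ by testing the equation with $u\chi^2$ or $(u-\varphi)\chi^2$, where $\chi$ is a cut-off function.

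\begin{theorem}[cf.\ \cite{LSU}, Chapter IV; \cite{Lieb96}, Chapters IV, V and VII]\label{Schauder}
Let $D$ be a model domain, $\sigma\in(0,1)$ and $0<c\le1/2$. Let $u$ be Lipschitz in $(D\cap B_{2c})\times(-c,0]$, with $\nabla^2u\in L^2_{\rm loc}$, and let
\[
u_\tau=\sum_{i,j}b_{ij}u_{y_iy_j}+f\quad\text{a.e.},
\]
where $(b_{ij})$ is uniformly positive definite and $b_{ij},f\in C^{\sigma,\sigma/2}$. In the boundary case, let $h\in C^{2,\sigma}$ and let $u$ have boundary value $\varphi\in C^{2+\sigma,1+\sigma/2}$. Then $\|u(\cdot,0)\|_{C^{2,\sigma}(\bar D\cap B_c)}$ is bounded in terms of $c$, $\sigma$, $\sup|u|$, the ellipticity constant, and the norms of $b_{ij}$, $f$, $h$, $\varphi$.
\end{theorem}

\textbf{Solutions.} Unless stated otherwise, a solution of \eqref{eq} is a Lipschitz function of $(x,t)$ that satisfies the equation in the sense of distributions. This is the regularity estimated in \cite{HK}; see also Theorem \ref{datathm} below. If $|p_t|,|f|\le M$, then
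\begin{equation}\label{slice}
|\nabla\cdot(K(|\nabla p|)\nabla p)(\cdot,t)|\le2M
\end{equation}
for almost every $t$. By Theorem \ref{C1}, the map $t\mapsto p(\cdot,t)$ is continuous into $C^1_{\rm loc}$. Therefore \eqref{slice} holds for every $t$.

\section{Weighted estimates for divergence-free fields}\label{weighted}

In this section we fix
\[
k\in[1/3,1)\quad\text{and}\quad a=1-k.
\]
Let $X$ be a real $3\times3$ matrix and $e$ a unit vector. In an orthonormal basis $e_1=e$, $e_2$, $e_3$, write
\[
X=\begin{pmatrix}X_{11}&Q^T\\ P&X'\end{pmatrix},\qquad P=(P_2,P_3)^T,\quad Q=(Q_2,Q_3)^T.
\]
Let $Z$ be the trace-free symmetric part of the $2\times2$ block $X'$, and let $\omega=(X_{23}-X_{32})/2$. With $|Z|$ the Frobenius norm, define
\begin{equation}\label{Fdef}
\F(X,e)=(P-kQ)\cdot(kP-Q)-\frac18|P-kQ|^2+\frac23\omega^2-a^2\Big(\frac32X_{11}^2+\frac15|Z|^2\Big).
\end{equation}
This is a quadratic form in $X$, and it does not depend on the choice of $e_2$, $e_3$. For a vector field $w$ we use the convention $(\nabla w)_{ij}=\partial_jw_i$.

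The first property of $\F$ is pointwise.

\begin{lemma}\label{pointwise}
Let $X=(I-\theta\,\nu\otimes\nu)H$, where $H$ is symmetric, $|\nu|=1$ and $0\le\theta\le a$. If $\tr X=0$, then $\F(X,e)\le0$ for every unit vector $e$.
\end{lemma}

\begin{proof}
Let $E$ and $\Omega$ be the symmetric and antisymmetric parts of $X$. We have $\Omega=\frac\theta2(H\nu\otimes\nu-\nu\otimes H\nu)$, and $E\nu-(1-\frac\theta2)H\nu$ is parallel to $\nu$. Hence
\[
\Omega=\rho'(E\nu\otimes\nu-\nu\otimes E\nu),\qquad 0\le\rho'=\frac\theta{2-\theta}\le\rho:=\frac a{1+k}.
\]
Choose $e_2$, $e_3$ so that $\nu=(\nu_1,\nu_2,0)$, and set $m=\nu_1E_{13}+\nu_2E_{23}$. Then
\begin{equation}\label{Omega}
\Omega_{12}=\rho'\big[\nu_1\nu_2(E_{11}-E_{22})-(\nu_1^2-\nu_2^2)E_{12}\big],\qquad
\Omega_{13}=-\rho'\nu_1m,\qquad \omega=-\rho'\nu_2m.
\end{equation}
For $j=2,3$, put $y_j=\Omega_{1j}-\rho E_{1j}$ and $z_j=\Omega_{1j}+\rho E_{1j}$. Since $P_j=E_{1j}-\Omega_{1j}$ and $Q_j=E_{1j}+\Omega_{1j}$,
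\[
P_j-kQ_j=-(1+k)y_j,\qquad kP_j-Q_j=-(1+k)z_j.
\]
Also $|Z|^2=2Z_{22}^2+2E_{23}^2$ and $\frac23\le\frac38(1+k)^2$. Dropping the term $-y_2^2/8$, we obtain $\F(X,e)\le(1+k)^2(I_1+I_2)$, where
\[
I_1=y_2z_2-\rho^2\Big(\frac32X_{11}^2+\frac25Z_{22}^2\Big),\qquad
I_2=y_3z_3-\frac18y_3^2+\frac38\omega^2-\frac25\rho^2E_{23}^2.
\]

Consider $I_1$. Because $\tr X=0$, we have $E_{11}-E_{22}=\frac32X_{11}-Z_{22}$. Using \eqref{Omega}, the identity $(2\nu_1\nu_2)^2+(\nu_1^2-\nu_2^2)^2=1$, and the Cauchy--Schwarz inequality twice, we get
\[
y_2z_2=\Omega_{12}^2-\rho^2E_{12}^2\le\frac{\rho^2}4\Big(\frac32X_{11}-Z_{22}\Big)^2
\le\frac{\rho^2}4\Big(\frac38+\frac58\Big)\Big(6X_{11}^2+\frac85Z_{22}^2\Big).
\]
Thus $I_1\le0$.

Consider $I_2$. By \eqref{Omega},
\[
\Omega_{13}^2+\omega^2+\rho(\Omega_{13}E_{13}+\omega E_{23})=\rho'(\rho'-\rho)m^2\le0.
\]
Together with $(2z_3-y_3)^2\ge0$, this gives
\[
y_3z_3-\frac18y_3^2\le\frac12(y_3+z_3)z_3=\Omega_{13}^2+\rho\,\Omega_{13}E_{13}\le-\omega^2-\rho\,\omega E_{23}.
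\]
Therefore $I_2\le-\frac58\big(\omega+\frac45\rho E_{23}\big)^2\le0$.
\end{proof}

The second property is that the weighted integral of $\F$ has the opposite sign. Denote
\[
\|w\|_\beta^2=\int_{\R^3}|w(x)|^2\,|x|^{-1-2\beta}dx.
\]

\begin{proposition}\label{coercive}
There are $\beta\in(k,1)$ and $c>0$, depending only on $k$, such that
\begin{equation}\label{coer}
\int_{\R^3}\F\Big(\nabla w,\frac x{|x|}\Big)|x|^{-1-2\beta}dx\ge c\,\|\nabla w\|_\beta^2
\end{equation}
for every divergence-free $w\in W^{1,2}_{\rm loc}(\R^3;\R^3)$ with $\|\nabla w\|_\beta+\|w/|x|\|_\beta<\infty$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Separation of variables.} Let $\beta\in[k,1)$, and write $x=re$ with $e\in S^2$. By assumption, $r^{-\beta}w$ belongs to $H^1(\R\times S^2)$ as a function of $(\log r,e)$. We take its Fourier transform in $\log r$, with dual variable $\xi$, and write the result as $Ae+V$, where $V$ is tangent to $S^2$. Put $z=\beta+i\xi$. The transform of $r^{1-\beta}\nabla w$ is then the matrix $X$ with blocks
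\[
X_{11}=zA,\qquad P=zV,\qquad Q=\nabla_SA-V,\qquad X'=\nabla_SV+AI,
\]
where $\nabla_S$ is the covariant derivative on the sphere. The condition $\nabla\cdot w=0$ becomes
\begin{equation}\label{divfree}
(z+2)A+\operatorname{div}_SV=0.
\end{equation}
Extend $\F$ to complex matrices as a Hermitian form. By Plancherel's theorem, it suffices to prove $\int_{S^2}\F(X,e)\ge c\int_{S^2}|X|^2$ with $c$ independent of $\xi$.

We have $|\omega|=|\operatorname{curl}_SV|/2$, and Bochner's formula on $S^2$ gives
\[
\int_{S^2}|Z|^2=\frac12\int_{S^2}\big(|\operatorname{div}_SV|^2+|\operatorname{curl}_SV|^2\big)-\int_{S^2}|V|^2.
\]
Let $Y$ run through a real orthonormal basis of spherical harmonics, with $-\Delta_SY=\Lambda Y$. Expand $A$ in the functions $Y$, and $V$ in the fields $\nabla_SY$ and $e\times\nabla_SY$. By \eqref{divfree}, $A$ has mean zero, and $(A,V)$ is a sum of multiples of the modes
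\[
(\Lambda Y,\ (z+2)\nabla_SY)\quad\text{and}\quad(0,\ e\times\nabla_SY),\qquad \Lambda\in\{2,6,12,\dots\}.
\]
We call these poloidal and toroidal, respectively. The formulas above show that the modes are mutually orthogonal for $\int_{S^2}|X|^2$ and for the integral of each term in \eqref{Fdef}. Hence they can be treated one at a time.

For a single mode, $P$ and $Q$ are scalar multiples of $\nabla_SY$ or of $e\times\nabla_SY$, whose squared $L^2$-norm is $\Lambda$. We denote these scalars by $P$ and $Q$ again, and divide all integrals by $\Lambda$. The values are
\[
\begin{array}{l|ccccc}
&P&Q&|X_{11}|^2&|Z|^2&|\omega|^2\\ \hline
\text{poloidal}&z(z+2)&\Lambda-2-z&\Lambda|z|^2&\frac12(\Lambda-2)|z+2|^2&0\\[2pt]
\text{toroidal}&z&-1&0&\frac12(\Lambda-2)&\frac14\Lambda
\end{array}
\]
Let $F_{\rm pol}$ and $F_{\rm tor}$ be the resulting values of $\Lambda^{-1}\int_{S^2}\F$, and put $\zeta=\xi^2$. The corresponding values of $\Lambda^{-1}\int_{S^2}|X|^2$ are at most $C(\Lambda+\zeta)^2$ and $C(\Lambda+\zeta)$. So we need
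\begin{equation}\label{symbols}
F_{\rm pol}\ge c(\Lambda+\zeta)^2,\qquad F_{\rm tor}\ge c(\Lambda+\zeta).
\end{equation}
The table also gives $|\partial_\beta F_{\rm pol}|\le C(\Lambda+\zeta)^2$ and $|\partial_\beta F_{\rm tor}|\le C(\Lambda+\zeta)$. Thus, if \eqref{symbols} holds for $\beta=k$, it holds for some $\beta>k$ with a smaller $c$. In the remaining steps we take $z=k+i\xi$.

\textbf{Step 2. Toroidal modes.} Direct substitution yields
\[
F_{\rm tor}=2k(1+k^2)-\frac{k^2}2+\Big(k-\frac18\Big)\zeta+\frac\Lambda6-\frac{a^2}{10}(\Lambda-2)\ge\frac{\Lambda+\zeta}{15}.
\]

\textbf{Step 3. Poloidal modes with $\Lambda=2$.} Here $P-kQ=z(z+2+k)$ and $kP-Q=z(kz+2k+1)$. Hence
\[
F_{\rm pol}=(k^2+\zeta)\Big[(1+k)^2\Big(2k+\frac32\Big)-3a^2+\Big(k-\frac18\Big)\zeta\Big].
\]
Since $3a^2\le4/3$, this satisfies \eqref{symbols}.

\textbf{Step 4. Poloidal modes with $\Lambda=6+\ell$, $\ell\ge0$.} We compute
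\begin{align*}
kQ-P&=2ka+k\ell+\zeta-i\xi(3k+2),\\
Q-kP&=a(k^2+3k+4)+\ell+k\zeta-i\xi(2k^2+2k+1).
\end{align*}
Set
\[
b_1=k^2+\frac{11}4k+4\ge5,\qquad b_2=(3k+2)\Big(2k^2+\frac{13}8k+\frac34\Big)\ge3.
\]
Then
\begin{align*}
F_{\rm pol}&=(2ka+k\ell+\zeta)\Big[ab_1+\Big(1-\frac k8\Big)\ell+\Big(k-\frac18\Big)\zeta\Big]+b_2\zeta\\
&\quad-a^2\Big[\frac32(6+\ell)(k^2+\zeta)+\frac1{10}(4+\ell)\big((k+2)^2+\zeta\big)\Big].
\end{align*}
This is a polynomial of degree two in $(\ell,\zeta)$. We check that its six coefficients are positive, using $a\le2/3$ and $a\le2k$.

$\bullet$ The coefficients of $\ell^2$ and $\zeta^2$ are $k(1-k/8)>0$ and $k-1/8>0$.

$\bullet$ The coefficient of $\ell\zeta$ is
\[
1-\frac k8+k\Big(k-\frac18\Big)-\frac85a^2\ge\frac78-\frac{32}{45}>0.
\]

$\bullet$ The coefficient of $\ell$ is
\[
kab_1+2ka\Big(1-\frac k8\Big)-a^2\Big(\frac32k^2+\frac{(k+2)^2}{10}\Big)\ge\frac52a^2-\frac{12}5a^2>0.
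\]

$\bullet$ The coefficient of $\zeta$ is
\[
ab_1+2ka\Big(k-\frac18\Big)+b_2-\frac{47}5a^2\ge\frac{15}2a^2+3-\frac{47}5a^2>0.
\]

$\bullet$ The constant term is
\[
a^2\Big(2k^3-\frac{39}{10}k^2+\frac{32}5k-\frac85\Big).
\]
The cubic in parentheses is increasing, because its derivative has negative discriminant. Its value at $k=1/3$ is $47/270>0$.

Consequently $F_{\rm pol}\ge c(1+\ell+\zeta)^2$. This completes the proof of \eqref{symbols}, and hence of \eqref{coer}.
\end{proof}

\section{H\"older estimates for the velocity}\label{velocity}

Let $k$, $a$ and $\beta$ be as in Proposition \ref{coercive}. Combining the two properties of $\F$ gives an a priori estimate that needs no regularity of $\theta$ and $\nu$.

\begin{proposition}\label{apriori}
Let $v\in C^1(B_1;\R^3)$ be bounded and divergence-free. Suppose that, at each point, $\nabla v$ has the form required in Lemma \ref{pointwise}. Then
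\[
[v]_{C^\beta(B_{1/2})}\le C(k)\,\|v\|_{L^\infty(B_1)}.
\]
\end{proposition}

\begin{proof}
We may assume $|v|\le1$. Fix $x_0\in B_{1/2}$ and move it to the origin. Let $\chi\in C_c^\infty(B_{1/2})$ equal $1$ on $B_{1/4}$, and put $v_1=\chi\,(v-v(0))$. The function $\nabla\cdot v_1=\nabla\chi\cdot(v-v(0))$ is bounded by $C$ and is supported in $\{1/4\le|x|\le1/2\}$. Let $v_2$ be the gradient of its Newtonian potential, so that $\nabla\cdot v_2=\nabla\cdot v_1$. Then
\[
\|v_2\|_{L^\infty(\R^3)}+\|\nabla v_2\|_{L^2(\R^3)}+\|\nabla v_2\|_{L^\infty(B_{1/8})}\le C.
\]

The field $w=v_1-v_2+v_2(0)$ is bounded and divergence-free, and $\nabla w\in L^2(\R^3)$. It is of class $C^1$ near the origin, and $w(0)=0$. Since $0<\beta<1$, Proposition \ref{coercive} applies to $w$. Furthermore,
\[
\nabla w=\chi\nabla v+G,\qquad G=(v-v(0))\otimes\nabla\chi-\nabla v_2,\qquad\|G\|_\beta\le C.
\]
Lemma \ref{pointwise} gives $\F(\nabla w-G,x/|x|)\le0$, hence $\F(\nabla w,x/|x|)\le C|G|(|\nabla w|+|G|)$. By \eqref{coer},
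\[
c\|\nabla w\|_\beta^2\le C\|G\|_\beta\big(\|\nabla w\|_\beta+\|G\|_\beta\big).
\]
Thus $\|\nabla w\|_\beta\le C$, and $\|\chi\nabla v\|_\beta\le C$. In the original coordinates, this implies
\[
\int_{B_r(x_0)}|\nabla v|^2dx\le Cr^{1+2\beta}\quad\text{for all }x_0\in B_{1/2}\text{ and }0<r\le1/4.
\]
The conclusion follows from Morrey's lemma.
\end{proof}

\begin{theorem}\label{velthm}
Let $4/3\le q<2$. There are $\beta\in(q-1,1)$ and $C$, depending only on $q$, with the following property. If $u$ is $q$-harmonic in $B_R\subset\R^3$ and $v=-|\nabla u|^{q-2}\nabla u$, then
\begin{equation}\label{velest}
[v]_{C^\beta(B_{R/4})}\le CR^{-\beta}\|v\|_{L^\infty(B_R)}.
\end{equation}
\end{theorem}

\begin{proof}
Take $k=q-1$, so that $a=2-q$. We may assume that $R=1$ and that $v$ is bounded. Let $u_\varepsilon$ be the function with the same boundary values as $u$ that minimizes $\int_{B_1}(\varepsilon^2+|\nabla u_\varepsilon|^2)^{q/2}dx$. It is well known that $u_\varepsilon$ is smooth in $B_1$ and tends to $u$ in $C^1_{\rm loc}(B_1)$ as $\varepsilon\to0$, see \cite{Lewis,DiB}. The field $v_\varepsilon=-(\varepsilon^2+|\nabla u_\varepsilon|^2)^{-a/2}\nabla u_\varepsilon$ is divergence-free, and $\nabla v_\varepsilon=(I-\theta\,\nu\otimes\nu)H$ with
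\[
\theta=\frac{a|\nabla u_\varepsilon|^2}{\varepsilon^2+|\nabla u_\varepsilon|^2},\qquad
\nu=\frac{\nabla u_\varepsilon}{|\nabla u_\varepsilon|},\qquad
H=-\frac{\nabla^2u_\varepsilon}{(\varepsilon^2+|\nabla u_\varepsilon|^2)^{a/2}}.
\]
Where $\nabla u_\varepsilon=0$, the unit vector $\nu$ is arbitrary. We apply Proposition \ref{apriori}, rescaled to $B_{1/2}$, to $v_\varepsilon$ and let $\varepsilon\to0$.
\end{proof}

Since $|\nabla u|=|v|^{1/(q-1)}$ and $\beta/(q-1)>1$, the gradient vanishes faster than linearly at a critical point. We record this for the exponents $q_1,\dots,q_N$.

\begin{corollary}\label{decay}
There are $\sigma_1\in(0,\alpha_1)$ and $C_0\ge1$ with the following property. If $1\le i\le N$ and $u$ is $q_i$-harmonic in $B_{2/3}$, with $|\nabla u|\le1$ and $\nabla u(0)=0$, then
\[
|\nabla u(y)|\le C_0|y|^{1+2\sigma_1}\quad\text{in }B_{2/3}.
\]
\end{corollary}

\section{Gradient estimates near stagnation points}\label{stagnation}

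We return to general polynomials. Fix $\lambda\in(0,1/2]$ with $C_0\lambda^{\sigma_1}\le1/2$, and set $\kappa=\lambda^{1+\sigma_1}$. The following lemma is the basic step of an iteration.

\begin{lemma}\label{onestep}
There are $\eta\in(0,1/2]$ and $\lambda'\in(0,\kappa]$, depending only on the exponents \eqref{exps}, with the following property. Let $g$ be normalized, let $D$ be a model domain, and let $u$ satisfy
\begin{equation}\label{small1}
u(0)=0,\qquad|\nabla u|\le1,\qquad|\nabla\cdot(K(|\nabla u|)\nabla u)|\le\eta\quad\text{in }D.
\end{equation}
In the boundary case, assume that $u$ has a boundary value $\varphi\in C^2$ and that
\begin{equation}\label{small2}
|\nabla^2h|\le\eta,\qquad|\nabla^2\varphi|\le\eta.
\end{equation}
Suppose $|\nabla u(0)|\le\eta$.

{\rm (i)} Then $|\nabla u|\le\kappa$ in $D\cap B_{\lambda'}$, and $s(\kappa)\ge\lambda'$.

{\rm (ii)} If also $a_i\ge1-\eta$ for some $i\ge1$, then $|\nabla u|\le\kappa$ in $D\cap B_\lambda$, and $s(\kappa)\ge\lambda$.
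\end{lemma}

\begin{proof}
The domain $D$ is star-shaped with respect to $(0,0,1/2)$, so $|u|\le2$. In the boundary case, $\varphi(0)=0$ and $|\nabla\varphi(0)|\le|\nabla u(0)|\le\eta$. Hence Theorem \ref{C1}(i) gives
\begin{equation}\label{compact}
\|u\|_{C^{1,\sigma_0}(\bar D\cap B_{3/4})}\le C.
\end{equation}

(i) Take $\eta\le\kappa/2$, and take $\lambda'\le\kappa$ with $C(\lambda')^{\sigma_0}\le\kappa/2$. The gradient bound follows from \eqref{compact}. By \eqref{smin}, $s(\kappa)\ge\kappa\ge\lambda'$.

(ii) Suppose the statement fails for $g_m$, $D_m$, $u_m$ with $\eta_m\to0$. Passing to a subsequence, we may assume that the index $i$ is fixed and that all the $D_m$ are of the same type. The coefficients of $g_m$ converge to those of $s^{\alpha_i}$. Therefore $s_m(\xi)\to\xi^{1/(1+\alpha_i)}$ uniformly on $[0,1]$. Since $\sigma_1<\alpha_i$, we have $s_m(\kappa)>\lambda$ for large $m$.

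In the interior case, \eqref{compact} shows that a subsequence of $u_m$ converges in $C^1(\bar B_{2/3})$. The limit $u$ is $q_i$-harmonic, with $|\nabla u|\le1$ and $\nabla u(0)=0$.

In the boundary case, $h_m\to0$ and $\varphi_m\to0$ in $C^2$. A subsequence of $u_m(y',y_3+h_m(y'))$ converges in $C^1(\bar B_{2/3}\cap\{y_3\ge0\})$. The limit $u$ is $q_i$-harmonic in the half ball and vanishes on $\{y_3=0\}$. Its odd reflection is of class $C^1$, and hence is $q_i$-harmonic in $B_{2/3}$. Again $|\nabla u|\le1$ and $\nabla u(0)=0$.

In both cases, Corollary \ref{decay} gives $|\nabla u|\le\kappa/2$ in $\bar B_\lambda$. Thus $|\nabla u_m|\le\kappa$ in $D_m\cap B_\lambda$ for large $m$, which is a contradiction.
\end{proof}

Now let $g$ be normalized, and let $p$ be a solution of \eqref{eq} in $U\times[t_0-1,t_0]$. We assume, for some $M\ge1$, that
\begin{equation}\label{H1}
\|\nabla p(\cdot,t_0)\|_{L^\infty(U)}\le M,\qquad
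\|p_t\|_{L^\infty(U\times(t_0-1,t_0))}\le M,\qquad
\|f\|_{C^{\gamma,\gamma/2}(U\times[t_0-1,t_0])}\le M.
\end{equation}
For boundary estimates we also assume
\begin{equation}\label{H2}
p=\Psi\ \text{ on }\Gamma\times[t_0-1,t_0],\qquad
\|\Psi\|_{C^{2+\gamma,1+\gamma/2}(\bar U\times[t_0-1,t_0])}\le M.
\end{equation}
For the rest of the paper,
\begin{equation}\label{sigma}
\sigma=\min\{\gamma,\ \sigma_1,\ \sigma_0,\ \alpha_1\sigma_0\}.
\end{equation}

\begin{proposition}\label{iteration}
Assume \eqref{H1}, and consider one of the following cases:

{\rm (I)} $B_R(x_0)\subset U$, and $\delta=\sigma_1$;

{\rm (B)} $x_0\in\Gamma$, \eqref{H2} holds, and $\delta=0$.

\noindent Then there is $r_*=r_*(x_0)\in[0,1]$ such that
\begin{equation}\label{growth}
|\nabla p(x,t_0)|\le C(r_*+|x-x_0|)^{1+\delta}\quad\text{for all }x\in U.
\end{equation}
If $r_*>0$, then $p(\cdot,t_0)$ is of class $C^{2,\sigma}$ in $U_*=U\cap B_{cr_*}(x_0)$, and
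\begin{equation}\label{core}
\|\nabla^2p(\cdot,t_0)\|_{L^\infty(U_*)}+r_*^\sigma\,[\nabla^2p(\cdot,t_0)]_{C^\sigma(U_*)}\le Cr_*^\delta.
\end{equation}
The constants depend on $M$ and $R$ in case {\rm (I)}, and on $M$ and $U$ in case {\rm (B)}.
\end{proposition}

\begin{proof}
\textbf{Step 1. The iteration.} In case (B), choose coordinates centered at $x_0$ in which $U$ is locally $\{x_3>h_0(x')\}$, with $h_0(0)=0$ and $\nabla h_0(0)=0$. Put $\varphi_0(x',t)=\Psi(x',h_0(x'),t)$.

Let $\mu_j=M\lambda^{(1+\delta)j}$. Starting from a small $r_0$, we construct radii $r_j$ such that
\begin{equation}\label{induct}
r_j\le\lambda^jr_0,\qquad\frac{r_j}{s(\mu_j)}\le r_0,\qquad|\nabla p(\cdot,t_0)|\le\mu_j\ \text{ in }U\cap B_{r_j}(x_0).
\end{equation}
For $j=0$ this follows from \eqref{smin} and \eqref{H1}.

Suppose \eqref{induct} holds for some $j$. Let $u_j$ be the function \eqref{scale} with $r=r_j$ and $\mu=\mu_j$, and let $D_j$ be the rescaled set $U\cap B_{r_j}(x_0)$. The time scale satisfies
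\[
\frac{r_j^2}{K(\mu_j)}=r_j\mu_j\frac{r_j}{s(\mu_j)}\le Mr_0^2.
\]
By \eqref{scale2} and \eqref{slice},
\begin{equation}\label{uj}
|\partial_\tau u_j|\le Mr_0,\qquad|\nabla\cdot(K_{\mu_j}(|\nabla u_j|)\nabla u_j)|\le2Mr_0.
\end{equation}
In case (B), the rescaled graph $h$ and boundary value $\varphi$ satisfy
\begin{equation}\label{dataj}
\nabla^2h=r_j\nabla^2h_0,\qquad\nabla^2\varphi=\frac{r_j}{\mu_j}\nabla^2\varphi_0,\qquad
\varphi_\tau=\frac{r_j}{s(\mu_j)}\partial_t\varphi_0,
\end{equation}
and $r_j/\mu_j\le r_0$ because $\delta=0$. Hence we can fix $r_0\le1$, independently of $j$ and $x_0$, so that $D_j$ is a model domain, the time scale is at most $1$, and $u_j(\cdot,0)$ satisfies \eqref{small1} and \eqref{small2} for the polynomial $g_{\mu_j}$.

We stop at step $j$, and put $r_*=r_j$, if
\begin{equation}\label{stop}
|\nabla u_j(0,0)|>\eta\qquad\text{or}\qquad a_0(\mu_j)\ge1-\eta.
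\end{equation}
Suppose \eqref{stop} fails. If $a_i(\mu_j)\ge1-\eta$ for some $i\ge1$, we put $r_{j+1}=\lambda r_j$. Otherwise we put $r_{j+1}=\lambda'r_j$ and call the step \emph{mixed}. Since $\mu_{j+1}\ge\kappa\mu_j$, Lemma \ref{onestep} gives in both situations
\[
|\nabla p(\cdot,t_0)|\le\mu_{j+1}\ \text{ in }U\cap B_{r_{j+1}}(x_0),\qquad
\frac{s(\mu_{j+1})}{s(\mu_j)}\ge s_{\mu_j}(\kappa)\ge\frac{r_{j+1}}{r_j}.
\]
This proves \eqref{induct} for $j+1$. If the process never stops, we put $r_*=0$.

\textbf{Step 2. The number of mixed steps.} At a mixed step, the $N+1$ numbers $a_i(\mu_j)$ add up to $1$ and are all less than $1-\eta$. So two of them, say with indices $i\ne l$, are at least $\eta/N$. By \eqref{amu},
\[
\frac\eta N\le\frac{a_i}{a_l}\,s(\mu_j)^{\alpha_i-\alpha_l}\le\frac N\eta.
\]
On the other hand, \eqref{theta} implies $s(\mu_{j+1})\le\lambda^{1/3}s(\mu_j)$ for every $j$. Thus, for each pair $(i,l)$, the number of such $j$ is bounded in terms of the exponents only, whatever the value of $a_i/a_l$. The total number of mixed steps is therefore bounded, and
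\begin{equation}\label{compare}
r_j\ge c\lambda^j,\qquad\mu_j\le Cr_j^{1+\delta}.
\end{equation}

Estimate \eqref{growth} is trivial for $|x-x_0|\ge r_0$. For $0<|x-x_0|<r_0$, let $j$ be the last constructed index with $|x-x_0|<r_j$. Then either $r_j=r_*$ or $|x-x_0|\ge\lambda'r_j$, and \eqref{growth} follows from \eqref{induct} and \eqref{compare}. For $x=x_0$ it follows by continuity.

\textbf{Step 3. The last scale.} Suppose the process stops at step $j$, and write $u=u_j$, $D=D_j$. By \eqref{small1} and \eqref{uj}, $|u|\le C$ in $D\times[-1,0]$. The rescaled source is bounded in $C^{\gamma,\gamma/2}$. In case (B), we have $\varphi(0,0)=0$ and $|\nabla\varphi(0,0)|\le1$, so \eqref{dataj} bounds $h$ in $C^{2,\gamma}$ and $\varphi$ in $C^{2+\gamma,1+\gamma/2}$.

Theorem \ref{C1}(i) bounds $u(\cdot,\tau)$ in $C^{1,\sigma_0}(\bar D\cap B_{3/4})$ for each $\tau\in[-1,0]$. Interpolation with the bound on $u_\tau$ shows that $\nabla u$ is H\"older continuous in $\tau$ with exponent $\sigma_0/(1+\sigma_0)\ge\sigma_0/2$. Hence
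\[
\|\nabla u\|_{C^{\sigma_0,\sigma_0/2}((\bar D\cap B_{1/2})\times[-1,0])}\le C.
\]
Choose $c\le1/4$ so that, on the cylinder $(D\cap B_{2c})\times(-c,0]$, the gradient $\nabla u$ takes values in the closed ball $\mathcal B$ with center $\nabla u(0,0)$ and radius $\eta/2$.

Let $\A$ be the matrix \eqref{Amat} for $g_{\mu_j}$. Under the first alternative in \eqref{stop}, we have $\eta/2\le|y|\le2$ on $\mathcal B$. There $\A$ is positive definite and Lipschitz, uniformly over all normalized polynomials. Under the second alternative, $a_0(\mu_j)\ge1/2$. Then \eqref{theta} and \eqref{Amat} give, for $0<|y|\le2$,
\[
cI\le\A(y)\le2I,\qquad\Big|\A(y)-\frac I{a_0(\mu_j)}\Big|+|y|\,|\nabla\A(y)|\le C|y|^{\alpha_1}.
\]
In either case, $\A$ is positive definite and H\"older continuous with exponent $\min\{1,\alpha_1\}$ on $\mathcal B$, with uniform bounds.

Difference quotients now show that $\nabla^2u\in L^2_{\rm loc}$ in the cylinder. So $u$ solves there the linear equation of Theorem \ref{Schauder} with $(b_{ij})=\A(\nabla u)$, and these coefficients are bounded in $C^{\sigma,\sigma/2}$ by \eqref{sigma}. It follows that $\|\nabla^2u(\cdot,0)\|_{C^\sigma(D\cap B_c)}\le C$. Finally, $\nabla^2p=(\mu_j/r_j)\nabla^2u$, and $\mu_j/r_j\le Cr_*^\delta$ by \eqref{compare}. This proves \eqref{core}.
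\end{proof}

\section{Interior estimates for the Hessian}\label{interior}

\begin{theorem}\label{intthm}
Let $g$ be normalized, with exponents \eqref{exps}, and let $p$ be a solution of \eqref{eq} that satisfies \eqref{H1}. Then $p(\cdot,t_0)\in C^{2,\sigma}_{\rm loc}(U)$. For every open $U'\Subset U$,
\begin{equation}\label{intest}
\|\nabla^2p(\cdot,t_0)\|_{C^\sigma(U')}\le C,
\end{equation}
where $C$ depends only on the exponents, $\gamma$, $M$ and $\operatorname{dist}(U',\Gamma)$. If $a_0=0$, then $\nabla^2p(\cdot,t_0)$ vanishes wherever $\nabla p(\cdot,t_0)$ does.
\end{theorem}

\begin{proof}
We omit $t_0$ from the notation, and apply case (I) of Proposition \ref{iteration} at each $x\in U'$. If $r_*(x)=0$, then \eqref{growth} shows that $\nabla p$ is differentiable at $x$ with $\nabla^2p(x)=0$. Together with \eqref{core}, this shows that $\nabla^2p$ exists at every point of $U'$, and that
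\[
|\nabla^2p(x)|\le Cr_*(x)^{\sigma_1}\le Cr_*(x)^\sigma.
\]
Let $x,y\in U'$ with $r_*(x)\ge r_*(y)$. If $|x-y|<cr_*(x)$, then \eqref{core} and $\sigma\le\sigma_1$ give $|\nabla^2p(x)-\nabla^2p(y)|\le C|x-y|^\sigma$. Otherwise,
\[
|\nabla^2p(x)|+|\nabla^2p(y)|\le Cr_*(x)^\sigma\le C|x-y|^\sigma.
\]
This proves \eqref{intest}. If $a_0=0$ and $\nabla p(x)=0$, then \eqref{stop} never occurs at $x$. Hence $r_*(x)=0$ and $\nabla^2p(x)=0$.
\end{proof}

For a steady flow with $f=0$ and arbitrary coefficients, we rescale by \eqref{scale} with $r=R$ and $\mu=\|\nabla p\|_{L^\infty(B_R)}$. Theorem \ref{intthm} with $M=1$ then gives \eqref{steady}. For pure powers we obtain the following.

\begin{theorem}\label{qthm}
Let $4/3\le q<2$ and $0<\gamma<1$. There is $\sigma=\sigma(q,\gamma)\in(0,1)$ such that the following statements hold in dimension three.

{\rm (i)} If $u\in W^{1,q}_{\rm loc}(U)$ is a weak solution of $-\Delta_qu=f$ with $f\in C^\gamma_{\rm loc}(U)$, then $u\in C^{2,\sigma}_{\rm loc}(U)$. Moreover, $\nabla^2u=0$ at every critical point of $u$.

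{\rm (ii)} If $u$ is $q$-harmonic in $B_1$, then $\|u\|_{C^{2,\sigma}(B_{1/2})}\le C\|u\|_{L^\infty(B_1)}$.

{\rm (iii)} If $u$ is $q$-harmonic in $\R^3$ and $u(x)=O(|x|^2)$ as $|x|\to\infty$, then $u$ is affine.
\end{theorem}

\begin{proof}
Take $N=1$ and $g(s)=s^{\alpha_1}$ with $\alpha_1=(2-q)/(q-1)\in(0,2]$. Weak solutions are locally Lipschitz \cite{DiB}. So (i) follows from Theorem \ref{intthm}, applied to $p(x,t)=u(x)$ in subdomains of $U$.

For (ii), we divide $u$ by its supremum norm and use Theorems \ref{C1}(i) and \ref{intthm}.

In (iii), the rescaled form of (ii) gives $|\nabla u|\le CR$ in $B_R$ for $R\ge1$. The right-hand side of \eqref{velest} is then at most $CR^{q-1-\beta}$, which tends to zero as $R\to\infty$. Hence $\nabla u$ is constant.
\end{proof}

\begin{remark}
The class $C^{2,\sigma}$ cannot be replaced by $C^3$ for any $q\in[4/3,2)$. Indeed, with $k=q-1$, there is a non-zero planar $q$-harmonic function that is homogeneous of degree
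\[
\frac16\Big(7+\frac1k+\sqrt{1+\frac{14}k+\frac1{k^2}}\,\Big)\in(2,3),
\]
see \cite{IM}. It is also $q$-harmonic as a function on $\R^3$.
\end{remark}

\section{Global estimates for the Hessian}\label{global}

\begin{theorem}\label{globthm}
Let $g$ be normalized, with exponents \eqref{exps}, and let $p$ be a solution of \eqref{eq} that satisfies \eqref{H1} and \eqref{H2}. Then
\[
\|\nabla^2p(\cdot,t_0)\|_{L^\infty(U)}\le C,
\]
where $C$ depends only on the exponents, $\gamma$, $M$ and $U$.
\end{theorem}

\begin{proof}
Let $x\in U$ and $d=\operatorname{dist}(x,\Gamma)$. By Theorem \ref{intthm}, we may assume $d\le1$. Choose $x_0\in\Gamma$ with $|x-x_0|=d$, and apply case (B) of Proposition \ref{iteration} at $x_0$. If $d<cr_*(x_0)$, then $|\nabla^2p(x,t_0)|\le C$ by \eqref{core}.

If $d\ge cr_*(x_0)$, then \eqref{growth} gives $|\nabla p(\cdot,t_0)|\le Cd$ in $B_d(x)$. Let $u$ be the function \eqref{scale}, centered at $(x,t_0)$, with $r=\mu=d$. By \eqref{smin}, we have $d/s(d)\le1$ and $d^2/K(d)\le1$. Hence $u$ satisfies \eqref{H1} in $B_1\times[-1,0]$, with $C$ in place of $M$. Theorem \ref{intthm}, applied with the polynomial $g_d$, yields
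\[
|\nabla^2p(x,t_0)|=|\nabla^2u(0,0)|\le C.\qedhere
\]
\end{proof}

We now express the bounds in terms of the data of the initial boundary value problem
\begin{equation}\label{ibvp}
\begin{cases}
p_t=\nabla\cdot(K(|\nabla p|)\nabla p)&\text{in }U\times(0,\infty),\\
p(\cdot,0)=p_0&\text{in }U,\\
p=\Psi&\text{on }\Gamma\times(0,\infty).
\end{cases}
\end{equation}
For $t\ge1$, denote $\mathcal N(t)=\|\Psi\|_{C^{2+\gamma,1+\gamma/2}(\bar U\times[t-1,t])}$.

\begin{theorem}\label{datathm}
Let $g$ be normalized, with exponents \eqref{exps}. Suppose that $p_0$ is Lipschitz, that $p_0=\Psi(\cdot,0)$ on $\Gamma$, and that
\[
|\nabla\cdot(K(|\nabla p_0|)\nabla p_0)|\le M,\qquad\sup_{t\ge1}\mathcal N(t)\le M.
\]
Let $p$ be the finite energy weak solution of \eqref{ibvp}.

{\rm (i)} For all $t\ge1$, one has $p(\cdot,t)\in C^{2,\sigma}_{\rm loc}(U)$ and
\[
\|\nabla^2p(\cdot,t)\|_{L^\infty(U)}\le C(M,U).
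\]

{\rm (ii)} With $M_\infty=\limsup_{t\to\infty}\mathcal N(t)$, one has
\[
\limsup_{t\to\infty}\|\nabla^2p(\cdot,t)\|_{L^\infty(U)}\le C(M_\infty,U).
\]
The last constant depends neither on $p_0$ nor on the coefficients of $g$.
\end{theorem}

\begin{proof}
(i) The map $y\mapsto K(|y|)y$ is monotone, so the comparison principle holds for \eqref{ibvp}. The functions $p_0+Mt$ and $p_0-Mt$ are a supersolution and a subsolution. Hence $|p(\cdot,\varepsilon)-p_0|\le M\varepsilon$ for all $\varepsilon>0$. Comparing $p(\cdot,t+\varepsilon)$ with $p(\cdot,t)\pm M\varepsilon$, we find that $|p_t|\le M$. Theorem \ref{C1}(ii), applied to the time slices, gives $|\nabla p|\le C(M,U)$. Theorems \ref{intthm} and \ref{globthm} now apply.

(ii) Choose $T$ so that $|\Psi_t|\le M_\infty+1$ for $t\ge T$. For $\varepsilon>0$ and either choice of sign, let
\[
w=\max\Big\{\pm\frac{p(\cdot,t+\varepsilon)-p(\cdot,t)}\varepsilon-M_\infty-1,\ 0\Big\}.
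\]
Then $0\le w\le M$, and $w=0$ on $\Gamma$ for $t\ge T$. By \eqref{theta}, \eqref{smin} and \eqref{Amat}, the map $y\mapsto K(|y|)y$ is strongly monotone on a ball containing the range of $\nabla p$. Testing the difference of the equations at times $t+\varepsilon$ and $t$ with $w^{m-1}$, we obtain
\[
\frac d{dt}\int_Uw^mdx+c\int_U|\nabla w^{m/2}|^2dx\le0\quad\text{for }t>T\text{ and }m\ge2,
\]
with $c$ independent of $m$ and $\varepsilon$. For $m=2$, Poincar\'e's inequality shows that $\|w(t)\|_{L^2}$ decays exponentially. Moser's iteration, exactly as for the heat equation, gives $\|w(t+1)\|_{L^\infty}\le C\|w(t)\|_{L^2}$. Both bounds are uniform in $\varepsilon$.

It follows that $|p_t|\le M_\infty+2$ for large $t$. Then $|\nabla p|\le C(M_\infty,U)$ for large $t$ by Theorem \ref{C1}(ii), and Theorem \ref{globthm} completes the proof.
\end{proof}

\begin{remark}
For the equation $p_t=\Delta_qp$ with $4/3\le q<2$, it is enough to assume $p_0\in L^\infty(U)$ in part (ii). This follows from the argument of B\'enilan and Crandall \cite{BC}. For $b>1$, the function $b^{-1/(2-q)}p(x,bt)$ is also a solution, and it differs from $p$ by $O(b-1)$ on the parabolic boundary of $U\times(0,T)$. By comparison, $t|p_t|$ is bounded in $U\times(0,T)$. Thus $p(\cdot,t)$ is an admissible initial datum in Theorem \ref{datathm} for every $t>0$.
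\end{remark}

\begin{remark}
In Theorem \ref{globthm}, the Hessian need not be continuous up to the boundary, even for steady flows with smooth data. Let $U$ be a ball and $x_0\in\Gamma$. Let $\psi_0\in C^\infty(\Gamma)$ have a non-degenerate critical point at $x_0$. Let $\psi_1\in C^\infty(\Gamma)$ be non-negative, not identically zero, and zero near $x_0$. For $|\tau|\le\pi/2$, let $u_\tau$ be $q$-harmonic in $U$ with boundary values $\psi_0\cos\tau+\psi_1\sin\tau$.

The normal derivative of $u_\tau$ at $x_0$ is continuous in $\tau$, by uniqueness and Theorem \ref{C1}(ii). By Hopf's lemma, it has opposite signs at $\tau=\pm\pi/2$. So $\nabla u_\tau(x_0)=0$ for some $|\tau|<\pi/2$. If this $u_\tau$ belonged to $C^2(\bar U)$, then $H=\nabla^2u_\tau(x_0)$ would be non-zero, and a blow-up at $x_0$ would show that $x\cdot Hx$ is $q$-harmonic in a half-space. This means $(\tr H)H^2=(2-q)H^3$. Every non-zero eigenvalue of $H$ would then equal $\tr H/(2-q)$, which forces $\operatorname{rank}H=2-q$. That is impossible.
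\end{remark}

\begin{remark}
Apart from the values of constants, sections \ref{stagnation}--\ref{global} use the dimension and the bound $\alpha_N\le2$ only through Theorem \ref{velthm}. In the plane, the rotated velocity is the gradient of a $q'$-harmonic function with $q'=q/(q-1)$. Hence \eqref{velest} holds there for all $q\in(1,2)$, by \cite{BK} and \cite[Section 2]{ATU}. The two-dimensional versions of Theorems \ref{intthm}, \ref{globthm} and \ref{datathm} are therefore valid for polynomials of any degree.
\end{remark}

\end{document}
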